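\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\SSS}{\mathcal S}
\newcommand{\CC}{\mathcal C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tp}{{\mathsf T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\veps}{\varepsilon}

\title[Angles in lattice orbits of higher rank]{Poisson spacing of angles\\ in lattice orbits of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
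The angles of the orbit of $\SL_2(\Z)$ in the hyperbolic plane have local statistics that encode the lengths of reciprocal geodesics. It is shown that nothing of this kind survives in higher rank. For every lattice in $\SL_n(\R)$, $n\geqslant 3$, and almost every observer, the corresponding angles converge to a Poisson process, and their gaps are exponentially distributed. For $n=3$ the full directions, which are flags, converge to a Poisson process for every observer.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SL_n(\R)$ and $K=\mathrm{SO}(n)$, and let $\PP$ be the symmetric space of positive definite matrices of determinant one, with action $g\cdot x=gxg^\tp$ and base point $o=\Id$. Write $x\in\PP$ as
\[
x=k\,e^{2\lambda(x)}k^\tp,\qquad k\in K,\quad \lambda(x)=\diag(\lambda_1,\dots,\lambda_n),\quad \lambda_1\geqslant\dots\geqslant\lambda_n .
\]
The Riemannian distance $d(o,x)$ is the Euclidean norm of $\lambda(x)$. The columns $u_1(x),\dots,u_n(x)$ of $k$ are the principal axes of $x$. Taken up to sign they form a flag $\xi(x)$, the Weyl chamber in which $x$ is seen from $o$. Denote by $\bar u\in\R^2=\mathbb C$ the first two coordinates of $u\in\R^n$, and define the \emph{angle} $\theta(x)\in\R/\Z$ by
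\[
\bar u_1(x)\in\R\, e^{\pi i\theta(x)} .
\]
In degenerate cases any choice may be made. For a lattice $\Gamma\subset G$ put $\OO=\Gamma\cdot o=\{\gamma\gamma^\tp:\gamma\in\Gamma\}$. This paper determines the spacing of the angles of the points of
\[
\OO_R(g)=\{x\in g\cdot\OO:\ d(o,x)\leqslant R\}
\]
as $R\to\infty$. The element $g\in G$ specifies the position and orientation of the observer. Other orbits are covered by conjugating $\Gamma$.

When $n=2$ and $\Gamma=\SL_2(\Z)$, the axes of the matrices $\gamma\gamma^\tp$ project to the reciprocal geodesics on the modular surface. Their angles are equidistributed \cite{Ni,Bo}. Boca, Pa\c sol, Popa and Zaharescu \cite{BPPZ} computed their pair correlation, whose density at the origin is a series over the lengths of these geodesics, with sum $0.7015\ldots$ instead of the Poisson value $1$. The formula was extended to other points and lattices in \cite{BPZ,KK}, and to real hyperbolic spaces in \cite{RS}. Marklof and Vinogradov \cite{MV} expressed all local statistics in these spaces through a randomly placed copy of the orbit, and Lutsko \cite{Lu} treated geometrically finite groups. In each of these results the limit is described in terms of the given group.

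The problem for lattices in other Lie groups is raised at the end of the introduction of \cite{BPPZ}. In higher rank the flags are equidistributed, by work of Gorodnik and Oh \cite{GO}; see also \cite{GN}. We know of no earlier result on their spacing for $\SL_n(\Z)$, $n\geqslant3$.

Normalize the volume on $\PP$ so that $\OO$ has density one, and let $N=N(R)$ be the volume of a ball of radius $R$. Then $\#\OO_R(g)\sim N$. Our main result is that the limit exists and does not depend on the lattice.

\begin{theorem}\label{T1}
Let $n\geqslant3$ and let $\Gamma$ be a lattice in $\SL_n(\R)$. For almost every $g\in G$ the following holds. If $s$ is uniformly distributed in $\R/\Z$, then the points
\[
N\big(\theta(x)-s\big),\qquad x\in\OO_R(g),
\]
with differences taken in $[-\frac12,\frac12)$, converge in distribution as $R\to\infty$ to the Poisson process of intensity one on $\R$.
\end{theorem}

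\begin{cor}\label{C1}
For almost every $g$ and all $L\geqslant0$, the proportion of gaps between consecutive angles of $\OO_R(g)$ that exceed $L/N$ tends to $e^{-L}$.
\end{cor}

For $n=3$ we can treat the whole flag, and then no observer is exceptional. The flags near the standard flag $\xi_0$ have the form $L(a,b,c)\xi_0$, where
\[
L(a,b,c)=\begin{pmatrix}1&0&0\\ a&1&0\\ c&b&1\end{pmatrix},
\]
and we magnify them by the dilations of this Heisenberg group.

\begin{theorem}\label{T2}
Let $\Gamma$ be a lattice in $\SL_3(\R)$, let $g\in G$ be arbitrary, and put $\veps=(2\pi^2/N)^{1/4}$. If $k$ is uniformly distributed in $K$, then the points $(a,b,c)$ defined by
\[
\xi(x)=k\,L(\veps a,\veps b,\veps^2c)\,\xi_0,\qquad x\in\OO_R(g),
\]
converge in distribution as $R\to\infty$ to the Poisson process of intensity one on $\R^3$.
\end{theorem}

In particular Theorem \ref{T2} applies to the singular vectors of the matrices in $\SL_3(\Z)$. We have not proved its analog for $n\geqslant4$. Both theorems concern convergence in distribution, and no claim is made about moments.

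A Poisson law for a number-theoretic sequence is usually proved by computing correlations of every order. This has been done for lacunary sequences \cite{RZ}, for lattice points on typical circles \cite{KL}, and for lattice points near curves with infinitely many random parameters \cite{Ma}. The present proofs use only first and second moments.

The mechanism is parallax. A small displacement of the observer moves the first axis of $x$, relative to the sphere at infinity, by an amount proportional to $e^{-2(\lambda_1-\lambda_2)}$. In the hyperbolic plane this factor has the same order for most points of a ball. In higher rank $\lambda_1-\lambda_2$ has Gaussian fluctuations of size $\sqrt R$, so the orbit splits into layers of very different sensitivity. (It matters here that the points are ordered by distance and not by a matrix norm.) A displacement of suitable size scrambles one layer and leaves the less sensitive layers in place. The layers are therefore asymptotically independent. Each of them rarely puts two points in one window, and a Poisson law follows, much as in Chen's method \cite{Ch}. The large flats of higher rank are also the source of the Poisson laws in \cite{DF,BG}, where independence comes from multiple mixing.

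Section \ref{S2} contains the lattice point estimates. In Section \ref{S3} we show that the first axes are separated far below the scale reached by equidistribution. Section \ref{S4} deduces two second moment estimates for a single layer, by the energy method of Kaufman \cite{Kau}. Theorem \ref{T1} is proved in Section \ref{S5} and Theorem \ref{T2} in Section \ref{S6}.

\section{Two lattice point estimates}\label{S2}

In this section we fix notation and collect what is needed about $\Gamma$. Throughout, $n\geqslant3$ and $g$ lies in a fixed compact set $\CC\subset G$ with $K\CC=\CC$. Estimates are uniform in $g\in\CC$, and $c$ in an exponent denotes a positive constant that may change. Our normalization of volume means that
\[
\int_{G/\Gamma}\sum_{x\in h\cdot\OO}f(x)\,dh=\int_\PP f\,d\!\vol,
\]
where $dh$ is the invariant probability measure. In polar coordinates $d\!\vol$ is a constant multiple of $J(\lambda)\,d\lambda\,dk$, where $J(\lambda)=\prod_{i<j}\sinh(\lambda_i-\lambda_j)$.

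Let $\rho=(\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2)$ and $t=R/|\rho|$. Laplace's method gives
\begin{equation}\label{2.1}
N\sim \mathrm{const}\cdot R^{(n-2)/2}e^{2|\rho|^2t},\qquad 2|\rho|^2=\tfrac16n(n^2-1)\geqslant4 .
\end{equation}
It also shows that, for $x$ uniform in the ball of radius $R$, the vector $(\lambda(x)-t\rho)/\sqrt R$ tends to a nondegenerate Gaussian vector in the hyperplane $\rho^\perp$ of the traceless diagonal matrices. Since $n\geqslant3$, the form $\lambda_1-\lambda_2$ does not vanish on $\rho^\perp$. Hence
\[
T(x)=\frac{\lambda_1(x)-\lambda_2(x)-t}{\sqrt R}
\]
has a nondegenerate Gaussian limit law, which we denote by $\varpi$.

We use the exponential decay of matrix coefficients \cite[Cor.~3.2]{KS}: for smooth $\varphi,\psi$ on $G/\Gamma$ and a suitable Sobolev norm $S$,
\begin{equation}\label{2.2}
\int\varphi(bh)\psi(h)\,dh=\int\varphi\int\psi+O\big(e^{-c\,d(o,b\cdot o)}S(\varphi)S(\psi)\big).
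\end{equation}

\begin{lemma}\label{L2}
{\rm(i)} For every interval $I\subseteq\R$ and every Lipschitz function $\psi$ of the flag,
\[
\sum_{\substack{x\in\OO_R(g)\\ T(x)\in I}}\psi(\xi(x))=\vol\{x: d(o,x)\leqslant R,\ T(x)\in I\}\int\psi+O\big(\|\psi\|_{\rm Lip}Ne^{-cR}\big).
\]
{\rm(ii)} Let $Q$ be a cube of fixed size in the Weyl chamber, whose distance from the walls tends to infinity. Then $\#\{x\in\OO:\lambda(x)\in Q\}\sim\vol\{x:\lambda(x)\in Q\}$.
\end{lemma}

\begin{proof}
This is the smoothing argument of \cite{DRS,EM}. Let $f$ be the function summed in (i). Multiplying $b\in G$ on both sides by elements within $\eta$ of the identity changes $\lambda(b\cdot o)$ by $O(\eta)$. It changes $\xi(b\cdot o)$ by $O(\eta)$ if all $\lambda_i-\lambda_{i+1}\geqslant1$. So the upper and lower envelopes $f^\pm$ of $f$ under these moves satisfy
\[
\int(f^+-f^-)\,d\!\vol\ll\|\psi\|_{\rm Lip}N(\eta R^{O(1)}+e^{-cR}).
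\]
The sum lies between the averages over these moves of the sums for $f^-$ and $f^+$. By unfolding and \eqref{2.2}, these averages equal $\int f^\pm+O(\|\psi\|_\infty\eta^{-O(1)}Ne^{-cR})$. Take $\eta=e^{-c'R}$ with $c'$ small. Part (ii) is proved in the same way, with $\eta\to0$ slowly.
\end{proof}

At smaller scales we use only that $\OO$ is uniformly discrete. Put
\[
\TT=\{x\in\OO:|\lambda(x)-t\rho|\leqslant R^{2/3}\},\qquad
U=\{\exp Z: Z^\tp=-Z,\ |Z_{ij}|\leqslant e^{-|i-j|t}\}.
\]
The $(i,j)$ entry of an element of $U$ is $O(e^{-|i-j|t})$.

\begin{lemma}\label{L3}
For $W\subseteq K$, the number of $y\in\TT$ of the form $k_ye^{2\lambda(y)}k_y^\tp$ with $k_y\in W$ is at most $Ne^{o(t)}$ times the Haar measure of $WU$.
\end{lemma}

\begin{proof}
Consider the set of $ke^{2\lambda}k^\tp$ with $k\in k_yU$ and $|\lambda-\lambda(y)|\leqslant1$. It lies within distance $o(t)$ of $y$, since the entries of $e^{-\lambda(y)}Ue^{\lambda}$ are at most $e^{o(t)}$. Its volume is $e^{o(t)}$, since $U$ has measure $\asymp e^{-2|\rho|^2t}$. By discreteness no point belongs to more than $e^{o(t)}$ of these sets. Comparing volumes gives the result.
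\end{proof}

\section{Separation of the first axes}\label{S3}

Put $\delta(x,y)=|u_1(x)\wedge u_1(y)|$. In this section we bound the contribution of close pairs to the sum of $1/\delta$.

\begin{proposition}\label{P4}
There is a set $\TT'\subseteq\TT$, independent of $g$, such that $\SSS(g)=\OO_R(g)\cap g\cdot\TT'$ contains all but $o(N)$ points of $\OO_R(g)$, and such that, outside a set of $g\in\CC$ of measure $O(e^{-cR})$,
\begin{equation}\label{3.1}
\sum_{\substack{x\neq y\in\SSS(g)\\ \delta(x,y)\leqslant\beta}}\min\Big(N,\frac1{\delta(x,y)}\Big)\ll N^2(\beta+e^{-cR})\qquad(0<\beta\leqslant1).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{L2} there is $c_0\in(0,1)$ such that a ball of radius $r\geqslant e^{-c_0t}$ in projective space contains $O(Nr^{n-1})$ first axes. This disposes of the pairs with $\delta\geqslant e^{-c_0t}$.

Write the remaining pairs as $(g\cdot x,g\cdot y)$ with $x,y\in\TT$. Fix $x$ and work in the basis of its axes, so that
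\[
\hat x:=x/x_{11}=\diag(1,\kappa_2,\dots,\kappa_n),\qquad\kappa_j=e^{-2(j-1)t+o(t)}.
\]
The first axis of $g\cdot x$ is spanned by $gv_x$, where $v_x$ is the top eigenvector of $xw$ and $w=g^\tp g$. By the implicit function theorem $v_x=e_1+O(\kappa_2)$, in the $C^1$ norm as a function of $w$. The same applies to $y$. Thus $\delta(g\cdot x,g\cdot y)\asymp\delta(x,y)$ if $\delta(x,y)\geqslant e^{-3t/2}$.

If $\delta(x,y)\ll r$, then the first row of any $k\in k_yU$ has $k_{12}\ll\max(r,e^{-t})$ and $k_{1j}\ll\max(r,e^{-2t})$ for $j\geqslant3$. Lemma \ref{L3} gives
\begin{equation}\label{3.2}
\#\{y\in\TT:\delta(x,y)\ll r\}\leqslant Ne^{o(t)}\max(r,e^{-t})\max(r,e^{-2t})^{n-2}.
\end{equation}
Since $\#\TT\leqslant Ne^{o(t)}$, the pairs with $e^{-3t/2}\leqslant\delta(x,y)\ll e^{-c_0t}$ contribute at most $N^2e^{-c_0t+o(t)}$.

From now on $\delta(x,y)<e^{-3t/2}$. Put $\hat y=y/y_{11}$, $\Delta=\hat y-\hat x$ and $D=\|\Delta\|$, so that $D\ll e^{-3t/2}$. We claim that
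\begin{equation}\label{3.3}
\operatorname{meas}\{g\in\CC:\delta(g\cdot x,g\cdot y)\leqslant r\}\ll r/D .
\end{equation}
Let $z=(1,z_2,\dots,z_n)$ be proportional to $wv_x$. It is bounded, because $w_{11}\gg1$. The map $g\mapsto z$ is $C^1$-close to the submersion $g\mapsto we_1/w_{11}$, so the distribution of $(z_2,\dots,z_n)$ has bounded density. Now $\hat xwv_x$ is parallel to $v_x$, and $\hat ywv_y$ to $v_y$. If $v_x$ and $v_y$ are $O(r)$ apart, it follows that $\hat xz\wedge\Delta z=\hat xz\wedge\hat yz=O(r)$. The $(1,j)$ coordinate of this bivector is
\[
\Delta_{j1}+\sum_{i\geqslant2}\Delta_{ji}z_i-\kappa_jz_j\sum_{i\geqslant2}\Delta_{1i}z_i .
\]
Let $c_1$ be a small constant. If $|\Delta_{ji}|\geqslant c_1D$ for some $i,j\geqslant2$, then the derivative of this coordinate in $z_i$ has constant sign and size $\gg D$. Otherwise $|\Delta_{j1}|\gg D$ for some $j$, and the coordinate itself has size $\gg D$. In both cases \eqref{3.3} follows. Hence the integral over $\CC$ of the term $(x,y)$ in \eqref{3.1} is $O(t/D)$.

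It remains to sum $1/D$. If $D\leqslant r$, then perturbation of eigenvectors gives $|u_1(y)\wedge e_1|\ll r$ and $|u_2(y)\wedge e_2|\ll r/\kappa_2$. So the first row of $k\in k_yU$ is restricted as in \eqref{3.2}, and the second row is within $O(r/\kappa_2+e^{-t})$ of $\pm e_2$. Given the first row, the second row of a random element of $K$ is uniform on a sphere of dimension $n-2$. Therefore, for $r\leqslant e^{-t}$,
\[
\#\{y:D\leqslant r\}\leqslant Ne^{-t+o(t)}\max(r,e^{-3t})^{n-2}.
\]
Put $r_*=e^{-(3n-11/2)t}$. The sum of $1/D$ over those $y$ with $D\geqslant r_*$ is then at most $Ne^{-t/2+o(t)}$. Let $\TT'$ be the set of $x\in\TT$ for which no $y\neq x$ has $D<r_*$. Markov's inequality gives \eqref{3.1}.

Finally we bound $\#(\TT\setminus\TT')$. Suppose $D<r_*$ and put $M=x^{-1/2}yx^{-1/2}$. This matrix has determinant one and is bounded away from $\Id$, and the entries of $M/M_{11}-\Id$ are $\Delta_{ij}/\sqrt{\kappa_i\kappa_j}$, where $\kappa_1=1$. If $n\geqslant4$ then $r_*=o(\kappa_n)$, a contradiction. So $\TT'=\TT$ in that case.

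If $n=3$, all these entries but the last diagonal one are at most $e^{-t/2+o(t)}$, and $M_{11}=e^{o(t)}$. Hence $d(x,y)=o(t)$ and $|M_{33}/M_{11}-1|\gg1$. It follows that $e_3$ is within $e^{-t/4}$ of an eigenvector of $M$ with simple eigenvalue. Write $x=\gamma\cdot o$ with $\gamma=ke^{\lambda}k'\in\Gamma$. Then $M=k'\cdot(\gamma^{-1}\cdot y)$, and $k'^\tp e_3$ is the first axis of $\gamma^{-1}\cdot o\in\TT$. This axis is therefore within $e^{-t/4}$ of an axis of one of the $e^{o(t)}$ points of $\OO$ at distance $o(t)$ from $o$. By Lemma \ref{L3} there are at most $Ne^{-t/2+o(t)}$ such $\gamma$. Also $g\cdot\TT$ contains all but $o(N)$ points of $\OO_R(g)$, by Laplace's method and discreteness. This completes the proof.
\end{proof}

\section{Pair correlation within a layer}\label{S4}

Fix a compact interval $I$ with $p=\varpi(I)>0$, and $A\geqslant1$. The corresponding \emph{layer} is $\SSS_I(g)=\{x\in\SSS(g):T(x)\in I\}$. With $\Lambda=R^{10}$ put
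\begin{align*}
\mathcal D(s)&=\Lambda^{-1}\#\{x\in\SSS_I(g):\theta(x)\in[s-\Lambda/N,s]\},\\
m(s)&=\#\{x\in\SSS_I(g):\|\theta(x)-s\|\leqslant A/N\}.
\end{align*}
We show that a layer is evenly spread just above the mean spacing, and has no clusters at the mean spacing.

\begin{proposition}\label{P5}
Outside a set of $g\in\CC$ of measure $O(R^{-2})$,
\[
\int_{\R/\Z}|\mathcal D(s)-p|\,ds=o(1),\qquad\int_{\R/\Z}(m(s)-1)_+\,ds\leqslant C_nA^2p^2+o(1),
\]
where $C_n$ depends only on $n$.
\end{proposition}

We need the following fact. Here $\theta(u)$ is the argument of $\bar u$ divided by $\pi$.

\begin{lemma}\label{L6}
Let $u,u'$ be unit vectors with $\delta=|u\wedge u'|>0$, and let $k$ be uniform in $K$. There is $C(\delta)=O(1)$ such that
\[
\Prob\big(\|\theta(ku)-\theta(ku')\|\leqslant\eta\big)=C(\delta)\,\eta/\delta+O(\eta^2/\delta^2).
\]
In particular this probability is $O(\eta/\delta)$.
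\end{lemma}

\begin{proof}
We may assume that $\eta/\delta$ is small. Let $s_1\geqslant s_2$ be the singular values of $v\mapsto\overline{kv}$ on the span of $u,u'$, and put $q=s_2/s_1$. For $n=3$ the ratio $q$ is uniform on $[0,1]$. For $n\geqslant4$ the joint density is proportional to $(s_1^2-s_2^2)\prod_i(1-s_i^2)^{(n-5)/2}$, see \cite{Ja}. In both cases $\Prob(q\leqslant r)=\mathrm{const}\cdot r+O(r^2)$. The angle $\phi$ between $u$ and the first singular direction is uniform and independent of $q$. With $\phi'=\phi+\arcsin\delta$,
\[
\tan\pi\|\theta(ku)-\theta(ku')\|=\frac{q\delta}{|\cos\phi\cos\phi'+q^2\sin\phi\sin\phi'|}.
\]
The event thus lies between the two events $q\leqslant\pi|\cos\phi\cos\phi'|\,\eta/\delta\pm O(\eta^3/\delta^3)$. Integrating over $\phi$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P5}]
We have $\SSS_I(kg)=k\cdot\SSS_I(g)$. So we may fix $g$ satisfying \eqref{3.1}, replace it by $kg$, and prove the estimates outside a set of $k\in K$ of measure $O(R^{-2})$. Put $\beta=R^{-10}$ and $r=R^{-100}$.

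Let $\mathcal D_0(s)$ be the number of angles of the layer in $[s-r,s]$, divided by $Nr$. Lemma \ref{L2} gives $\|\mathcal D_0-p\|_1=o(1)$ for every $k$. Moreover
\[
\|\mathcal D-\mathcal D_0\|_2^2=N^{-2}\sum_{x,y}\Psi(\theta(x)-\theta(y)),
\]
where $\Psi$ is the autocorrelation of $\frac N\Lambda\mathbf 1_{[0,\Lambda/N]}-\frac1r\mathbf 1_{[0,r]}$. The function $\Psi$ is even, is supported on $[-r,r]$, and has integral zero. It satisfies $\int|\Psi'|\ll N/\Lambda$ and $\int_0^r\eta|\Psi'(\eta)|\,d\eta\ll1$. The diagonal contributes $O(1/\Lambda)$. For $x\neq y$, integration by parts and Lemma \ref{L6} give
\[
|\E\,\Psi(\theta(x)-\theta(y))|\ll\min\big(N,\ 1/\delta,\ r/\delta^2\big),\qquad\delta=\delta(x,y).
\]
The last bound holds because the linear term of the lemma integrates to zero. Using \eqref{3.1} for $\delta\leqslant\beta$ we obtain
\[
\E\|\mathcal D-\mathcal D_0\|_2^2\ll\Lambda^{-1}+\beta+r\beta^{-2}\ll R^{-10},
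\]
and the first estimate follows from Markov's inequality.

For the second, write $m(m-1)=Q_0+Q$, where $Q_0$ counts the ordered pairs with $\delta\leqslant\beta$. Since $Q_0$ and $Q$ are integers,
\[
(m-1)_+\leqslant\sqrt{Q_0+Q}\leqslant Q_0+Q/\Lambda+\min(Q,\Lambda^2).
\]
By Lemma \ref{L6} and \eqref{3.1}, $\E\int(Q_0+Q/\Lambda)\,ds\ll R^{-10}$. Markov's inequality disposes of these terms.

Put $\eta=\pi A/N$. For $\ell\in S^{n-1}$ count the pairs $x,y\in\SSS_I(g)$ with $\delta(x,y)>\beta$ and $|\ell\cdot u_1(x)|,|\ell\cdot u_1(y)|\leqslant\eta$. Let $F(\ell)$ be the minimum of this count and $\Lambda^2$. Then
\[
\int\min(Q,\Lambda^2)\,ds\leqslant\mathcal RF(k):=\int_0^1F\big(k^{-1}(-\sin\pi s,\cos\pi s,0,\dots,0)\big)\,ds .
\]
Let $F^\flat(\ell)$ be the average of $F$ over the cap of radius $r$ about $\ell$. Consider a pair whose axes span the plane $E$. It is counted on a proportion $O(\eta^2/\delta r^2)$ of this cap, and not at all unless the projection of $\ell$ to $E$ has length at most $2r$. By Lemma \ref{L2}, applied to balls of radius $R^{-200}$, the sum over pairs is at most a constant times $p^2N^2$ times the corresponding integral over independent uniform axes, with $3r$ in place of $2r$. For such axes $E$ is uniform and independent of $\delta$, and $1/\delta$ is integrable. Hence
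\[
F^\flat(\ell)\ll_n p^2N^2\cdot\frac{\eta^2}{r^2}\cdot r^2\ll A^2p^2\qquad\text{for all }\ell .
\]

It remains to compare $F$ with $F^\flat$. Let $P_j$ be the Gegenbauer polynomial of $S^{n-1}$ with $P_j(1)=1$, so that $P_j(\cos\phi)\ll(j\sin\phi)^{-1/2}$. On harmonics of even degree $j>0$, the operator $\mathcal R^*\mathcal R$ acts by $\int_0^1P_j(\cos\pi s)\,ds\ll j^{-1/2}$. Averaging over caps acts by $1+O(\min(1,j^2r^2))$. Therefore
\[
\|\mathcal R(F-F^\flat)\|_2^2\ll r^{1/2}\Lambda^4=R^{-10},
\]
and a last application of Markov's inequality completes the proof.
\end{proof}

\section{Parallax and the spacing of the angles}\label{S5}

\subsection{Moving the observer}
For $z\in\R^2$ put $b_z=\Id+z_1E_{31}+z_2E_{32}$. This matrix does not change the first two coordinates of a vector, so it affects $\theta$ only through parallax. Write $\kappa(x)=e^{-2(\lambda_1(x)-\lambda_2(x))}$, and let $u_{i3}$ be the third coordinate of $u_i$.

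\begin{lemma}\label{L7}
Fix $B>0$, and let $x\in\SSS(g)$ have $|\bar u_1|\gg R^{-B}$. For small $z$,
\[
\theta(b_z\cdot x)=\theta(x)+\omega(x)\cdot z+O\big(R^{O(1)}\kappa(x)|z|^2\big),
\]
where $\omega(x)=\kappa(x)\big(\omega_0(\xi(x))+O(e^{-t})\big)$ and
\[
\omega_0=\frac{\bar u_1\wedge\bar u_2}{\pi|\bar u_1|^2}\,\big(u_{23}\bar u_1+u_{13}\bar u_2\big).
\]
\end{lemma}

\begin{proof}
Let $w=b_z^\tp b_z$, and let $v=u_1+\sum_{j\geqslant2}v_ju_j$ be the top eigenvector of $xw$. The first axis of $b_z\cdot x$ is spanned by $b_zv$, and $\overline{b_zv}=\bar v$. With $\kappa_j=e^{2(\lambda_j-\lambda_1)}$, the eigenvector equation reads $v_j=\kappa_j(u_j\cdot wv)/(u_1\cdot wv)$. It gives $v_j\ll\kappa|z|$, and then
\[
v_j=\frac{\kappa_j}{1-\kappa_j}\big(u_{j3}\bar u_1+u_{13}\bar u_j\big)\cdot z+O(\kappa|z|^2).
\]
The argument of $\bar v$ differs from that of $\bar u_1$ by
\[
\sum_{j\geqslant 2}v_j\frac{\bar u_1\wedge\bar u_j}{|\bar u_1|^2}+O\Big(\frac{\kappa^2|z|^2}{|\bar u_1|^2}\Big).
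\]
Finally $\kappa_2$ and $\kappa_3/\kappa_2$ are both $e^{-2t+o(t)}$.
\end{proof}

\subsection{Independence of the layers}
Fix disjoint compact intervals $I_1<\dots<I_J$, and put $p_j=\varpi(I_j)$ and $\SSS_j=\SSS_{I_j}$. The first layer is the most sensitive. Fix a smooth $f\geqslant0$ supported in $[-A,A]$, and put $\varphi=1-e^{-f}$, $\mu=\int\varphi$,
\[
Z_j(s)=\sum_{x\in\SSS_j(g)}f\big(N(\theta(x)-s)\big),\qquad F_j=\exp\Big(-\sum_{i>j}Z_i\Big).
\]

\begin{proposition}\label{P8}
For $1\leqslant j\leqslant J$, outside a set of $g\in\CC$ of measure $O(R^{-2})$,
\[
\int F_{j-1}\,ds=(1-\mu p_j)\int F_j\,ds+O_n(A^2p_j^2)+o(1).
\]
\end{proposition}

\begin{proof}
Let $T_1=\max I_j$, and choose $\eta>0$ so that the later intervals lie above $T_1+2\eta$. Put
\[
\sigma=N^{-1}\exp\big(2t+2(T_1+\eta)\sqrt R\,\big).
\]
By \eqref{2.1}, $\sigma\leqslant e^{-2t+o(t)}$. Moreover
\begin{equation}\label{5.1}
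e^{2\eta\sqrt R}\leqslant N\kappa\sigma\leqslant e^{O(\sqrt R)}\ \text{ on }\SSS_j,\qquad N\kappa\sigma\leqslant e^{-2\eta\sqrt R}\ \text{ on }\SSS_i,\ i>j.
\end{equation}
Let $z$ be uniform in $[0,\sigma]^2$. Haar measure is invariant under $g\mapsto b_zg$. After enlarging $\CC$, it is therefore enough to fix $g$ and prove the formula at $g'=b_zg$, outside a set of $z$ of probability $O(R^{-2})$, under the assumption that $g'$ satisfies Proposition \ref{P5} for $I_j$. Primes will denote quantities at $g'$.

By Lemma \ref{L2} the sets $\SSS_i(g')$ and $b_z\cdot\SSS_i(g)$ differ by $o(N)$ points, and only $o(N)$ points have $|\bar u_1|<1/R$. By Lemma \ref{L7} and \eqref{5.1}, the other angles of the later layers move by $o(1/N)$. Hence $\|F_j'-F_j\|_1=o(1)$ uniformly in $z$.

Put $Y'(s)=\sum_{x\in\SSS_j(g')}\varphi(N(\theta(x)-s))$. Then $0\leqslant Y'-(1-e^{-Z_j'})\leqslant(m'-1)_+$, and so
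\begin{equation}\label{5.2}
\int(F_j'-F_{j-1}')=\int(1-e^{-Z_j'})F_j'=\int Y'F_j+O_n(A^2p_j^2)+o(1).
\end{equation}
Define
\[
\Phi(\theta)=\int\varphi(v)F_j(\theta-v/N)\,dv,\qquad\Phi^\flat(\theta)=\frac N\Lambda\int_0^{\Lambda/N}\Phi(\theta+v)\,dv .
\]
These functions are bounded, have Lipschitz constant $O(N)$, and do not depend on $z$. We have $\int Y'F_j=N^{-1}\sum_{x\in\SSS_j(g')}\Phi(\theta(x))$, while Proposition \ref{P5} gives
\[
\frac1N\sum_{x\in\SSS_j(g')}\Phi^\flat(\theta(x))=\int\Phi\,\mathcal D'=\mu p_j\int F_j+o(1).
\]
On $\SSS_j$ the error term in Lemma \ref{L7} is $o(1/N)$. So the two sums differ by $W(z)+o(1)$, where
\[
W(z)=\frac1N\sum_{x\in\SSS_j(g)}(\Phi-\Phi^\flat)\big(\theta(x)+\omega(x)\cdot z\big).
\]
Here $\omega(x)$ is the gradient computed in Lemma \ref{L7}, taken to be $0$ if $\bar u_1=0$. By \eqref{5.2} and Chebyshev's inequality it suffices to show that $\E W^2\ll R^{-3}$.

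The function $\Pi(\xi,\xi')=|\bar u_1|^2|\bar u_1'|^2\,\omega_0(\xi)\wedge\omega_0(\xi')$ is a polynomial on $K\times K$. It is not identically zero, since $\omega_0\not\equiv0$ and a rotation of $\xi'$ in the first two coordinates rotates $\omega_0(\xi')$. So for $B$ large the set where $|\Pi|\leqslant2R^{-B}$ has measure $O(R^{-3})$. By Lemma \ref{L2}, all but $O(N^2R^{-3})$ pairs $x,y\in\SSS_j(g)$ have $|\Pi|\geqslant R^{-B}$.

For such a pair $|\bar u_1|\gg R^{-B}$ at both points. By Lemma \ref{L7}, the vector $e\in\R^2$ with $\omega(x)\cdot e=1$ and $\omega(y)\cdot e=0$ has $|e|\leqslant R^{O(1)}/\kappa(x)$. For $0\leqslant v\leqslant\Lambda/N$, the translation $z\mapsto z+ve$ changes the law of $z$ by $O(R^{O(1)}e^{-2\eta\sqrt R})$ in total variation, by \eqref{5.1}. It leaves the term of $y$ unchanged, and averaging over $v$ turns $\Phi$ into $\Phi^\flat$ in the term of $x$. The expected product of the two terms is therefore $O(R^{-3})$, as required.
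\end{proof}

\subsection{Proof of Theorem \ref{T1} and Corollary \ref{C1}}
Let $\mathcal L_R(f)$ be the integral over $s$ of $\exp(-\sum f(N(\theta(x)-s)))$, the sum being over all of $\OO_R(g)$. Removing a point changes this integral by at most $N^{-1}\int f$. Since $F_J=1$, Proposition \ref{P8} gives
\[
\mathcal L_R(f)=\prod_j(1-\mu p_j)+O_f\Big(\sum_jp_j^2+1-\sum_jp_j\Big)+o(1)
\]
outside a set of measure $O(R^{-2})$, provided that all $\mu p_j\leqslant1$. By the Borel--Cantelli lemma this holds for almost every $g$ along $R_l=l^{2/3}$. As $R_{l+1}-R_l\to0$, passing to an intermediate $R$ adds $o(N)$ points and multiplies $N$ by $1+o(1)$. So it holds along all $R$.

Now take a sequence of families of intervals with $\max p_j\to0$ and $\sum p_j\to1$. We obtain $\mathcal L_R(f)\to e^{-\mu}$ for almost every $g$. Exhaust $G$ by sets $\CC$ and use a countable dense set of $f$. Since $\mathcal L_R$ is uniformly Lipschitz for the $L^1$ norm, the convergence then holds for almost every $g$ and all continuous $f\geqslant0$ of compact support. The limit is the Laplace functional of the Poisson process, and Theorem \ref{T1} follows \cite[Thm.~16.16]{Ka}.

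Let $s_i/N$ be the gaps. The probability that a window of length $L/N$ is empty equals $N^{-1}\sum_i(s_i-L)_+$, and it tends to $e^{-L}$. These functions of $L$ are convex, so their derivatives converge for $L>0$. This proves Corollary \ref{C1} for $L>0$, and the case $L=0$ follows by monotonicity. \qed

\section{The spacing of flags for $n=3$}\label{S6}

We first prove a Poisson law for a randomly placed orbit, and then transfer it to a fixed observer, following the strategy of \cite{MV}.

Write $x\in\PP$ uniquely as $L(a,b,c)e^{H}\cdot o$ with $H$ diagonal, and put
\[
\alpha=H_1-H_2,\quad\beta=H_2-H_3,\quad s=\alpha+\beta,\quad\tau=\tfrac12(\beta-\alpha).
\]
Then $H=\frac s2(1,0,-1)+\frac\tau3(-1,2,-1)$, and $d\!\vol$ is a constant multiple of $e^{2s}\,da\,db\,dc\,ds\,d\tau$. A \emph{cell} is a set
\[
C=\big\{x:\ (a,b,c)\in W,\ \ s+\tfrac14\log R\in I',\ \ \tau/\sqrt R\in I\big\},
\]
where $W\subset\R^3$ is a fixed bounded set with null boundary and $I,I'$ are fixed compact intervals. We require $I$ or $-I$ to lie in $[T_0,\frac32T_0]$ for some $T_0>0$. The volume of a cell does not depend on $R$.

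\subsection{Pair correlation in a cell}
For $x=h\cdot o$ define
\[
\nu_x(E)=\int_K\#\{y\in\OO\setminus\{o\}:hk\cdot y\in E\}\,dk .
\]
As in \cite{BPPZ}, we count pairs according to their relative position. Unfolding gives
\begin{equation}\label{6.1}
\int_{G/\Gamma}\sum_{x\neq y\in h\cdot\OO}F(x,y)\,dh=\iint F(x,y)\,d\nu_x(y)\,d\!\vol(x).
\end{equation}

\begin{lemma}\label{L9}
Let $C$ be a cell with $I\subset(0,\infty)$, and fix $\eta>0$. Suppose that the coordinates of $x$ satisfy
\[
|a|e^{\alpha}\ll e^{-\eta\sqrt R},\qquad b,\ c-ab,\ s+\tfrac14\log R=O(1),\qquad\tau\in\sqrt R\,I+O(1).
\]
Then, uniformly in $x$,
\[
\nu_x\{y\in C:\tau(y)\geqslant\tau-1\}\leqslant\vol\{y\in C:\tau(y)\geqslant\tau\}+o(1).
\]
\end{lemma}

\begin{proof}
Write $y=L(a,b,c)e^H\cdot M$. The coordinates of $M$ are
\[
a'=(a_y-a)e^\alpha,\quad b'=(b_y-b)e^\beta,\quad c'=\big(c_y-ba_y-(c-ab)\big)e^{s},\quad H'=H_y-H.
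\]
After decreasing $\eta$ we have $a'\ll e^{-\eta\sqrt R}$, $c'\ll R^{-1/4}$, $s'=O(1)$ and $-1\leqslant\tau'\ll\sqrt R$. We must estimate the $\nu_o$-measure of this set of $M$.

\emph{Case I: $|b'|\leqslant R$.} Confine $\tau'$ to a unit interval. Then $\lambda(M)=\frac{\tau'}3(2,-1,-1)+O(\log R)$, and by discreteness at most $R^{O(1)}e^{2\tau'}$ points of $\OO$ have such a $\lambda$. Also
\[
|M_{21}|=|a'|e^{2H_1'}\ll e^{-\eta\sqrt R-2\tau'}\|M\|.
\]
For a fixed $X\in\OO\setminus\{o\}$ we claim that
\begin{equation}\label{6.2}
\Prob\big(|(k\cdot X)_{21}|\leqslant r\|X\|\big)\ll r\log(1/r)\qquad(r\leqslant\tfrac12).
\end{equation}
Indeed $(k\cdot X)_{21}=|Xv\wedge v|\cos\phi$, where $v\in S^2$ and $\phi$ are independent and uniform. In the eigenbasis of $X$ we have $|Xv\wedge v|^2=\sum_{i<j}(\mu_i-\mu_j)^2v_i^2v_j^2$. As $X$ is bounded away from $o$, this is $\gg\|X\|^2v_i^2(1-v_i^2)$ for $i=1$ or for $i=3$. So $|Xv\wedge v|\leqslant r\|X\|$ has probability $O(r)$, which gives \eqref{6.2}. Case I therefore contributes $R^{O(1)}e^{-\eta\sqrt R}=o(1)$.

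\emph{Case II: $|b'|>R$.} Let $E$ be this set of $M$. We have $M=L(a',0,c')\cdot M_0$, where $M_0=L(0,b',0)e^{H'}\cdot o$ is block diagonal. Its $2\times2$ block has one eigenvalue $\gg R^2e^{2H_1'}$ and one $\ll R^{-2}e^{2H_1'}$. So $e_1$ is the middle axis of $M_0$, and the gaps of $\lambda^0=\lambda(M_0)$ are at least $\log R-O(1)$.

Let $\phi$ be the angle of the axes of the block. We use $(a',c',\phi,\lambda^0)$ as coordinates on the region where $|a'|,|c'|<R^{-1/5}$ and the gaps of $\lambda^0$ exceed $\frac12\log R$. There $d\!\vol$ is a constant multiple of
\[
J_0(\lambda^0)\,da'\,dc'\,d\phi\,d\lambda^0,\qquad J_0(\lambda)=e^{3\lambda_2}\sinh(\lambda_1-\lambda_3).
\]
Fix $a',c',\phi$. Then $M=he^{2\lambda^0}h^\tp$ with $h$ within $o(1)$ of $K$, so $\lambda(M)=\lambda^0+o(1)$. The derivative of $\lambda_1(M)$ in $\lambda_j^0$ is $v_j^2$, where $v$ is the unit top eigenvector of $e^{\lambda^0}h^\tp he^{\lambda^0}$, and $v=\pm e_1+o(1)$. The inverse matrix gives the same information about $\lambda_3$. Hence $\lambda^0\mapsto\lambda(M)$ has derivative $\Id+o(1)$, and $(a',c',\phi,\lambda)$ are also coordinates.

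Comparing with polar coordinates, we see that on this region the invariant probability measure of the $K$-orbit with parameter $\lambda$ is a fixed constant times
\[
(1+o(1))\,J_0(\lambda)J(\lambda)^{-1}\,da'\,dc'\,d\phi .
\]
Fix a small $r>0$, and let $E^+$ be obtained from $E$ by letting $\lambda^0$ vary by $O(r)$. Both $\log J$ and $\log J_0$ are Lipschitz here. So if $\lambda$ and $\tilde\lambda$ lie in one cube of side $r$, the measure of $E$ on the first orbit is at most $1+O(r)$ times the measure of $E^+$ on the second. Averaging over $\tilde\lambda$ and applying Lemma \ref{L2}(ii), we find
\[
\nu_o(E)\leqslant(1+O(r)+o(1))\vol(E^+).
\]
Passing from $E$ to $E^+$ moves $M_0$ a distance $O(r)$. This leaves $a_y,c_y$ unchanged, changes $H_y$ by $O(r)$, and changes $b_y$ by $O(e^{-\beta(y)})=o(1)$. It therefore adds $O(r)+o(1)$ to the volume. Now let $r\to0$.
\end{proof}

\subsection{Independence of cells}

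\begin{proposition}\label{P10}
Let $C_1,\dots,C_J$ be cells with disjoint intervals $I_j$ and volumes $v_j\leqslant1$. For $h$ uniform in $G/\Gamma$, the probability that $h\cdot\OO$ misses all the cells is $\prod(1-v_j)+O(\sum v_j^2)+o(1)$.
\end{proposition}

\begin{proof}
Let $C$ be the cell whose interval $I$ lies furthest to the right, let $v$ be its volume, and suppose that $T_0=\min I>0$. Choose $\eta\in(0,T_0/10)$ so that the other intervals lie below $T_0-2\eta$. Put
\[
u_q=\Id+qE_{12},\qquad|q|\leqslant q_0=e^{-2(T_0-\eta)\sqrt R}.
\]
A direct calculation shows that $u_q$ fixes $H_3$ and $c-ab$, and acts on the other coordinates by
\begin{equation}\label{6.3}
b\mapsto b-q(c-ab),\qquad\zeta\mapsto\frac{\zeta}{1+q\zeta},\quad\text{where }\zeta=a+ie^{-\alpha}.
\end{equation}
On the other cells $q|\zeta|^2=o(1)$, so all coordinates change by $o(1)$. Let $F(h)$ be the indicator of the event that the other cells are empty. It follows that $F(u_qh)-F(h)\to0$ in $L^2$, uniformly in $q$.

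On $C$ we have $q|\zeta|\ll e^{-\eta\sqrt R}$. Thus $H$ changes by $o(1)$, and $a$ becomes $(1+o(1))(a+q|\zeta|^2)$. Consequently $u_q\cdot x$ satisfies the hypotheses of Lemma \ref{L9} for all $x\in C$. Moreover $u_q\cdot C$ is disjoint from $C$ unless $q\ll e^{-2T_0\sqrt R}=o(q_0)$.

Let $X(h)=\#(h\cdot\OO\cap C)$. Consider the pairs $x\neq y$ in $h\cdot\OO$ with $x\in C$ and $u_q\cdot y\in C$. By \eqref{6.1} and Lemma \ref{L9}, the expected number of such pairs with $\tau(u_q\cdot y)\geqslant\tau(x)$ is
\[
\int_C\nu_{u_q\cdot x}\{y\in C:\tau(y)\geqslant\tau(x)\}\,d\!\vol(x)\leqslant\tfrac12v^2+o(1).
\]
The remaining pairs satisfy the same bound, on exchanging the two points and replacing $q$ by $-q$. For $q=0$ this gives $\E X(X-1)\leqslant v^2+o(1)$.

Let $\bar X(h)$ be the average of $X(u_qh)$ over $0\leqslant q\leqslant q_0$. The diagonal contributes $o(1)$ to $\E\bar X^2$, so $\E\bar X^2\leqslant v^2+o(1)$. Since $\E\bar X=v$, we have $\bar X\to v$ in $L^2$. Invariance of $dh$ and the Cauchy--Schwarz inequality now give
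\[
\E(XF)=\E(\bar XF)+o(1)=v\,\E F+o(1).
\]
As $0\leqslant X-\mathbf 1_{X\geqslant1}\leqslant X(X-1)$, the probability that all cells are empty is $(1-v)\E F+O(v^2)+o(1)$.

In this way we remove the cells with positive intervals one at a time. For the others, apply the isometry $x\mapsto w_0x^{-1}w_0$, where $w_0$ is the antidiagonal permutation matrix. It carries $\OO$ to the orbit of another lattice, and maps $(a,b,c,s,\tau)$ to $(-b,-a,ab-c,s,-\tau)$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Let $W\subset\R^3$ be a finite union of bounded boxes, of Lebesgue measure $|W|$. At $\xi_0$ the invariant probability measure on flags has density $1/2\pi^2$ in the coordinates $(a,b,c)$. So the expected number of rescaled points in $W$ tends to $|W|$. By Kallenberg's criterion \cite[Prop.~16.17]{Ka}, it suffices to show that $W$ is empty with probability tending to $e^{-|W|}$.

Let $\Omega$ be the set of $X\in\PP$ with $d(o,X)\leqslant R$ and $\xi(X)=L(\veps a,\veps b,\veps^2c)\xi_0$ for some $(a,b,c)\in W$. Put $h_\veps=\diag(\veps,1,\veps^{-1})$ and $\Omega'=h_\veps\cdot\Omega$. Then $\vol\Omega'\to|W|$, and we are counting the points of $h_\veps k^{-1}g\cdot\OO$ in $\Omega'$.

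We first approximate $\Omega'$ by cells. Let $X=Le^H\cdot o$ have both gaps of $\lambda(X)$ equal to $\log(1/\veps)+O(\sqrt R)$, and suppose that $\xi(X)$ or $L\xi_0$ is within $O(\veps)$ of $\xi_0$. The first column of $L$ is proportional to $Xe_1$, and the last row of $L^{-1}$ to $X^{-1}e_3$. The matrices $X$ and $X^{-1}$ contract fixed neighborhoods of their first axes by a factor $\veps^2e^{O(\sqrt R)}$. Hence $\xi(X)$ and $L\xi_0$ differ by $o(\veps^2)$, and $\lambda(X)=H+o(1)$. Conjugation by $h_\veps$ takes $L(\veps a,\veps b,\veps^2c)$ to $L(a,b,c)$. So on the range where $s+\frac14\log R$ and $\tau/\sqrt R$ are bounded, \eqref{2.1} shows that $\Omega'$ is given, up to errors $o(1)$ in the coordinates, by
\[
(a,b,c)\in W,\qquad s+\tfrac14\log R\leqslant\mathrm{const}-\tfrac{\sqrt2}3\,\tau^2/R .
\]
By Laplace's method this range carries all but an arbitrarily small part of the volume. Given $\eta>0$, we can therefore find cells $C_j$ as in Proposition \ref{P10}, contained in $\Omega'$ for large $R$, with $v_j\leqslant\eta$ and $\sum v_j\geqslant|W|-\eta$.

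Next we show that Proposition \ref{P10} remains true for $h=h_\veps k^{-1}g$. If $f$ is a smooth function on $G/\Gamma$ with bounded derivatives, then for a suitable $l$
\begin{equation}\label{6.4}
\int_Kf(h_\veps k^{-1}g\Gamma)\,dk=\int f+O\big(\veps^{c}\|f\|_{C^l}\big).
\end{equation}
This follows from \eqref{2.2} as in \cite{KM}: one thickens $K$ by a neighborhood of radius $\veps^{c'}$ in the upper triangular group, which conjugation by $h_\veps$ does not expand.

Let $C=\bigcup C_j$, and let $V$ be the ball of radius $e^{-R^{2/3}}$ about the identity in $G$. Its elements change the coordinates of points of $C$ by $o(1)$. Hence $C^+=\bigcup_{u\in V}u\cdot C$ and $C^-=\bigcap_{u\in V}u\cdot C$ differ in volume by $o(1)$. Convolve the indicators of the events that $C^\pm$ are empty with a smooth bump function supported in $V$. This yields a minorant and a majorant for the indicator that $C$ is empty. Their $C^l$ norms are $e^{O(R^{2/3})}$ and their integrals differ by $o(1)$. So \eqref{6.4} gives the claim.

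The probability that $C$ is empty is thus $e^{-|W|}+O(\eta)+o(1)$. Applying the claim to each cell separately shows that the expected number of points in $C$ is at least $|W|-O(\eta)-o(1)$. The expected number in $\Omega'\setminus C$ is therefore $O(\eta)+o(1)$. Letting $\eta\to0$ completes the proof. \qed

\begin{thebibliography}{BPPZ}
\bibitem[BG]{BG} M. Bj\"orklund, A. Gorodnik, \emph{Poisson approximation and Weibull asymptotics in the geometry of numbers}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem[Bo]{Bo} F. P. Boca, \emph{Distribution of angles between geodesic rays associated with hyperbolic lattice points}, Q. J. Math. 58 (2007).
\bibitem[BPPZ]{BPPZ} F. P. Boca, V. Pa\c sol, A. A. Popa, A. Zaharescu, \emph{Pair correlation of angles between reciprocal geodesics on the modular surface}, Algebra Number Theory 8 (2014).
\bibitem[BPZ]{BPZ} F. P. Boca, A. A. Popa, A. Zaharescu, \emph{Pair correlation of hyperbolic lattice angles}, Int. J. Number Theory 10 (2014).
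\bibitem[Ch]{Ch} L. H. Y. Chen, \emph{Poisson approximation for dependent trials}, Ann. Probab. 3 (1975).
\bibitem[DF]{DF} D. Dolgopyat, B. Fayad, \emph{Deviations of ergodic sums for toral translations II. Boxes}, Publ. Math. IH\'ES 132 (2020).
\bibitem[DRS]{DRS} W. Duke, Z. Rudnick, P. Sarnak, \emph{Density of integer points on affine homogeneous varieties}, Duke Math. J. 71 (1993).
\bibitem[EM]{EM} A. Eskin, C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).
\bibitem[GN]{GN} A. Gorodnik, A. Nevo, \emph{Counting lattice points}, J. Reine Angew. Math. 663 (2012).
\bibitem[GO]{GO} A. Gorodnik, H. Oh, \emph{Orbits of discrete subgroups on a symmetric space and the Furstenberg boundary}, Duke Math. J. 139 (2007).
\bibitem[Ja]{Ja} A. T. James, \emph{Normal multivariate analysis and the orthogonal group}, Ann. Math. Statist. 25 (1954).
\bibitem[Ka]{Ka} O. Kallenberg, \emph{Foundations of Modern Probability}, 2nd ed., Springer, 2002.
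\bibitem[KS]{KS} A. Katok, R. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES 79 (1994).
\bibitem[Kau]{Kau} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968).
\bibitem[KK]{KK} D. Kelmer, A. Kontorovich, \emph{On the pair correlation density for hyperbolic angles}, Duke Math. J. 164 (2015).
\bibitem[KM]{KM} D. Kleinbock, G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).
\bibitem[KL]{KL} P. Kurlberg, S. Lester, \emph{Poisson spacing statistics for lattice points on circles}, arXiv:2112.08522.
\bibitem[Lu]{Lu} C. Lutsko, \emph{Directions in orbits of geometrically finite hyperbolic subgroups}, arXiv:1811.11054.
\bibitem[Ma]{Ma} P. Major, \emph{Poisson law for the number of lattice points in a random strip with finite area}, Probab. Theory Related Fields 92 (1992).
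\bibitem[MV]{MV} J. Marklof, I. Vinogradov, \emph{Directions in hyperbolic lattices}, J. Reine Angew. Math. 740 (2018).
\bibitem[Ni]{Ni} P. Nicholls, \emph{A lattice point problem in hyperbolic space}, Michigan Math. J. 30 (1983).
\bibitem[RS]{RS} M. S. Risager, A. S\"odergren, \emph{Angles in hyperbolic lattices: the pair correlation density}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem[RZ]{RZ} Z. Rudnick, A. Zaharescu, \emph{The distribution of spacings between fractional parts of lacunary sequences}, Forum Math. 14 (2002).
\end{thebibliography}

\end{document}
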